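\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Xinf}{X_\infty}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dv}{div}

\title{Poincar\'e duality and Liu's monodromy conjecture\\ for Berkovich surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

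\begin{document}
\maketitle

\begin{abstract}
We prove Liu's monodromy conjecture for surfaces: over an algebraically closed non-archimedean field whose residue field is algebraic over a finite field, the monodromy operator identifies the tropical Dolbeault groups $\HH^{p,q}$ and $\HH^{q,p}$ of every smooth proper surface. We also show that all these groups are finite dimensional and satisfy Poincar\'e duality. In any dimension $n$ we prove finiteness and duality for the groups $\HH^{n,q}$, and the conjecture in bidegree $(n,0)$. No assumption is made on the reduction.
\end{abstract}

\section{Introduction}

The Dolbeault cohomology of a smooth complex projective variety is finite dimensional, satisfies duality, and is symmetric in its two indices. In tropical geometry, Mikhalkin and Zharkov proposed that the symmetry should come from the eigenwave homomorphism \cite{MZ}. Jell, Rau and Shaw identified the eigenwave on $\HH^{1,q}$ with the boundary map of the tropical exponential sequence, and combined this with Poincar\'e duality to obtain a Lefschetz $(1,1)$-theorem for tropical manifolds \cite{JRS}. They also discuss two symmetry conjectures. The first, due to Mikhalkin and Zharkov, was proved for smooth projective tropical varieties by Amini and Piquerez \cite{AP}. This paper is about the second, due to Liu, which concerns algebraic varieties.

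Throughout, $K$ is an algebraically closed field, complete for a non-trivial non-archimedean absolute value, whose residue field $k$ is algebraic over a finite field. An example is $\mathbb C_p$. For a variety $X$ over $K$, the forms of Chambert-Loir and Ducros on the Berkovich space $X^{\an}$ define real vector spaces $\HH^{p,q}(X)$, the tropical Dolbeault groups \cite{CLD}. Liu constructed a monodromy operator
\[
N\colon \HH^{p,q}(X)\to \HH^{p-1,q+1}(X),
\]
which is the analogue of the eigenwave. He conjectured that $N^{p-q}\colon\HH^{p,q}(X)\to\HH^{q,p}(X)$ is an isomorphism for $p\ge q$ whenever $X$ is smooth and proper \cite[Conjecture 5.2]{Liu}.

For curves, symmetry, finiteness and duality are due to Jell \cite{Jell}, after the case of Mumford curves \cite{JW}. Liu proved the conjecture in bidegree $(1,0)$ for varieties with a strictly semistable model over a local field. There are also injectivity results in bidegree $(p,0)$, see \cite[Theorem 1.1 and Remark 1.2]{Liu}. The theorems on tropical manifolds do not apply here, because the tropicalisations of $X$ are usually singular. Indeed, symmetry, finiteness and duality all fail for curves when the residue field is $\mathbb C$ \cite{Jell, Liu}.

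\begin{thm}\label{thm:surface}
Let $X$ be a smooth proper connected surface over $K$.
\begin{enumerate}
\item[\rm(1)] All the groups $\HH^{p,q}(X)$ are finite dimensional.
\item[\rm(2)] The integration pairing $\HH^{p,q}(X)\times\HH^{2-p,2-q}(X)\to\R$ is perfect for all $p,q$.
\item[\rm(3)] The map $N^{p-q}\colon\HH^{p,q}(X)\to\HH^{q,p}(X)$ is an isomorphism for all $p\ge q$.
\end{enumerate}
\end{thm}

The main difficulty lies in the forms of top degree, and we treat these in every dimension. Recall that $\HH^{0,q}(X)=\HH^q(X^{\an},\R)$.

\begin{thm}\label{thm:top}
Let $X$ be a smooth proper connected variety of dimension $n$ over $K$. For every $q$ the group $\HH^{n,q}(X)$ is finite dimensional and the integration pairing
\[
\HH^{n,q}(X)\times \HH^{0,n-q}(X)\to\R
\]
is perfect. Moreover, $N^n\colon\HH^{n,0}(X)\to\HH^{0,n}(X)$ is an isomorphism.
\end{thm}

We do not settle the remaining bidegrees of the conjecture for $n\geq3$.

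To prove these theorems we pass to the limit over all polystable alterations of $X$. This limit is also the limit of their skeleta. Each skeleton carries a sheaf of balanced $n$-forms, and for a cofinal family of skeleta it is the dualising sheaf. The task is then to show that every balanced form is locally a combination of forms $d'\log|f_1|\wedge\dots\wedge d'\log|f_n|$.

This is a question about the strata of the special fibre: every top cycle of the dual complex of a normal crossing divisor has to come from symbols (Theorem \ref{thm:symbols}). For curves it says that divisors of degree zero over $k$ are torsion. In higher dimension it is a statement of the kind predicted by the generalised Tate conjecture for function fields, see \cite[Conjecture 4.16]{BS}. Section \ref{sec:symbols} proves it by a second moment estimate over large finite fields, in the spirit of Garland's method \cite{Gar}.

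In Section \ref{sec:skeleta} we compare forms with sheaves on skeleta, and in Section \ref{sec:PD} we prove the two theorems. The last section lists some consequences.

\section{Preliminaries}

We write $v=-\log|\cdot|$, and abbreviate simple normal crossing to snc. From now on $X$ is smooth, proper and connected of dimension $n\ge1$ over $K$.

\subsection{Forms and the monodromy operator}

Let $\T^p_\Z$ be the sheaf of abelian groups generated by the forms $d'v(f_1)\wedge\dots\wedge d'v(f_p)$, where the $f_i$ are invertible analytic functions. Set $\T^p=\T^p_\Z\otimes\R$. Then $\T^p$ is the sheaf of $d''$-closed $(p,0)$-forms, and
\[
\HH^{p,q}(X)=\HH^q(X^{\an},\T^p),
\]
see \cite[Section 3]{Liu}. The germ of $v(f)$ at $x$ does not change when $f(x)$ is slightly perturbed in the completed residue field $\mathcal H(x)$. So we may always take the $f_i$ to be rational functions, and $\T^p_x$ is a quotient of the Milnor $K$-group $K^M_p(\mathcal H(x))\otimes\R$.

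We use three facts from \cite{CLD}. A form given on a tropical chart vanishes exactly when it vanishes on the tropicalisation. All $(p,q)$-forms have zero germs along a subvariety of dimension less than $\max(p,q)$. Integration gives a non-zero map $\HH^{n,n}(X)\to\R$, which is multiplied by the degree under pull-back along an alteration.

By \cite[Lemma 3.2]{Liu}, the operator $N^n$ on $(n,0)$-forms is $n!$ times the flip $J$ which exchanges $d'$ and $d''$, and
\begin{equation}\label{eq:adjoint}
N\alpha\wedge\beta=-\alpha\wedge N\beta
\end{equation}
when the first degrees of $\alpha$ and $\beta$ add up to $n+1$. Let $\Aff$ be the sheaf of real combinations of the functions $v(f)$. Since $Nd'\varphi=d''\varphi$, the operator $N$ on $\HH^{1,0}$ is, up to sign, the boundary map of the exponential sequence
\begin{equation}\label{eq:exp}
0\to\R\to\Aff\to\T^1\to0.
\end{equation}

\subsection{Polystable models and skeleta}

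Let $\X$ be a projective scheme of relative dimension $n$ over the valuation ring $K^\circ$. It is \emph{strictly polystable} if it is Zariski locally \'etale over a product of an affine space and of schemes $\{z_0\cdots z_r=\varpi\}$ with $0<|\varpi|<1$. We recall the structure of its skeleton $\Delta$ from \cite{Ber99}.

The skeleton is a finite regular cell complex whose cells are products of simplices. The cells $\sigma$ correspond to the strata of the special fibre. The closure $Y_\sigma$ of a stratum is smooth and projective of dimension $n-\dim\sigma$. Its boundary is an snc divisor with strata $Y_\tau$ for $\tau\supsetneq\sigma$. The functions $v(z_i)$ define a continuous surjection $\rho\colon\X_K^{\an}\to\Delta$. If $\St\sigma$ is the open star and $\spe$ is the specialisation map, then
\[
U_\sigma:=\rho^{-1}(\St\sigma)=\spe^{-1}(Y_\sigma).
\]
Locally along $Y_\sigma$, a rational function $f$ which is invertible on $U_\sigma$ is the product of a constant, a monomial in the $z_i$, and a unit. Hence $v(f)$ is a cellwise affine function on $\St\sigma$. In particular, a morphism of strictly polystable schemes induces a cellwise affine map of skeleta, compatible with $\rho$.

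Let $M_\sigma$ be the lattice spanned by the differentials $dv(z_i)$ on $\sigma$. An $n$-cell $t\supset\sigma$ corresponds to a point $y=Y_t$ of $Y_\sigma$. The kernel $M_t^\sigma$ of $M_t\to M_\sigma$ has a basis formed by the $dv(z_i)$ for those $z_i$ which cut out the boundary of $Y_\sigma$ at $y$. Ordering these coordinates gives a lexicographic valuation $\nu_t\colon k(Y_\sigma)^*\to M_t^\sigma$ with centre $y$. If $f$ is invertible on $U_\sigma$ and is a unit at the generic point of $Y_\sigma$, then
\begin{equation}\label{eq:slope}
dv(f)|_t=\nu_t(f|_{Y_\sigma}).
\end{equation}

\subsection{The tower of alterations}

Fix an algebraic closure of $K(X)$, with automorphism group $G$ over $K(X)$. A \emph{model} is a projective strictly polystable scheme $\X$, together with an alteration $\X_K\to X$ and an embedding of its function field in this closure. Every integral projective flat $K^\circ$-scheme has a projective strictly polystable alteration \cite{ALPT}. Therefore the models form a directed system, and their generic fibres are cofinal among the alterations of $X$. Set
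\[
\Xinf=\varprojlim_{\X}\X_K^{\an},
\]
and let $\T^p$ and $\Aff$ also denote the limit sheaves on $\Xinf$. Sheaf cohomology is continuous for inverse systems of compact Hausdorff spaces, so
\[
\HH^q(\Xinf,\T^p)=\varinjlim_\X\HH^{p,q}(\X_K).
\]
The group $G$ acts on this space with finite orbits. Dividing by degrees gives a non-zero $G$-invariant integral on $\HH^n(\Xinf,\T^n)$.

\begin{lemma}\label{lem:limit}
The preimages of the sets $U_\sigma$ form a basis of the topology of $\Xinf$, and $\Xinf=\varprojlim\Delta$.
\end{lemma}

\begin{proof}
Let $W\subset\X_K^{\an}$ be an open neighbourhood of the image of $x\in\Xinf$. Model functions are dense in the continuous functions and are stable under maxima \cite[Section 7]{Gub}. So there is a model function $\varphi\ge0$ which is positive at $x$ and zero outside $W$. On a finer model, $\varphi$ comes from a cellwise affine function on the skeleton. It is then positive on the open star of the cell whose interior contains $\rho(x)$. This proves the first claim. Hence the continuous surjection $\Xinf\to\varprojlim\Delta$ is injective, and both spaces are compact Hausdorff.
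\end{proof}

\begin{lemma}\label{lem:descent}
The map $\HH^{p,q}(X)\to\HH^q(\Xinf,\T^p)^G$ is an isomorphism for $p=0$ and $p=n$. If $n=2$, it is also an isomorphism in bidegrees $(1,0)$ and $(1,2)$, and in bidegree $(1,1)$ it identifies $\HH^{1,1}(X)$ with an orthogonal direct summand. The groups $\HH^{0,q}(X)$ are finite dimensional.
\end{lemma}

\begin{proof}
Let $Z\subset X$ be a smooth locally closed subvariety of codimension $c>0$. Using \'etale coordinates and \cite[Theorem 3.4.1]{Ber93}, each point of $Z^{\an}$ has a basis of neighbourhoods $W\times B$, with $W\subset Z^{\an}$ open and $B$ an open polydisc. The spaces $W\times B$ and $W\times(B\setminus0)$ retract fibrewise onto the products of $W$ with the tropicalisations of $B$ and $B\setminus 0$, and both tropicalisations are contractible. Removing strata one at a time, we get $\HH^q(X^{\an},\R)=\HH^q(U^{\an},\R)$ for every dense open $U\subset X$. This group is finite dimensional for quasi-projective $U$ \cite{HL}. The same applies to each $\X_K$. If $U'$ is the normalisation of $U$ in a finite normal extension of $K(X)$, then $U^{\an}$ is the quotient of $U'^{\an}$ by the automorphism group. This proves the case $p=0$.

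Next let $X'\to X$ be a normal modification, and let $\pi\colon X''\to X'$ be its normalisation in a finite normal extension. Then $\T^p\to(\pi_*\T^p)^G$ is injective because $\pi$ is finite and surjective. It is surjective because rational Milnor $K$-groups satisfy Galois descent. The varieties $X''$ are cofinal among alterations, so
\[
\HH^q(\Xinf,\T^p)^G=\varinjlim_{X'}\HH^{p,q}(X').
\]
The sheaf $\T^n$ vanishes along proper subvarieties. Hence $\HH^{n,q}(X')=\HH^q_c(U^{\an},\T^n)$ for every dense open $U\subset X'$, which proves the case $p=n$.

If $n=2$, sequences of point blow-ups are cofinal among the $X'$. Let $b\colon X'\to X$ blow up a point $P$, with exceptional curve $E$. By the local product structure above, $\T^1$ restricts on $E^{\an}$ to the sheaf $\T^1$ of $E$. We have $\HH^{1,1}(E)=\R$ and $\HH^{1,q}(E)=0$ for $q\neq1$ \cite{JW}. The Leray spectral sequence gives $\HH^{1,0}(X)=\HH^{1,0}(X')$ and an exact sequence
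\[
0\to\HH^{1,1}(X)\to\HH^{1,1}(X')\to\HH^{1,1}(E)\to\HH^{1,2}(X)\to\HH^{1,2}(X')\to0.
\]
The Chern class of $\OO(E)$ is non-zero on $E$. It has representatives supported arbitrarily close to $E^{\an}$, while any $(1,1)$-form on $X$ vanishes near $P$. So it spans an orthogonal complement of $\HH^{1,1}(X)$, and the remaining claims follow.
\end{proof}

\section{Balanced chains and symbols}\label{sec:symbols}

In this section $Y$ is a smooth connected projective variety of dimension $d\ge1$ over $k$, and $D=\sum D_i$ is an snc divisor. We write $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=Y$. Set
\[
\mathfrak F(Y)=\prod_\nu{\textstyle\bigwedge^d}(\Gamma_\nu\otimes\R),
\]
where $\nu$ runs over the valuations of $k(Y)/k$ and $\Gamma_\nu$ is the value group. A \emph{symbol} is an element $\{f_1,\dots,f_d\}=(\nu(f_1)\wedge\dots\wedge\nu(f_d))_\nu$ with $f_j\in k(Y)^*$.

A \emph{corner} $(E;y)$ consists of smooth divisors $E_1,\dots,E_d$ with snc sum and a point $y\in\bigcap E_j$. Let $[E;y]\in\mathfrak F(Y)$ have component $\nu(E_1)\wedge\dots\wedge\nu(E_d)$ if $\nu$ has centre $y$, and component $0$ otherwise. A valuation of rational rank $d$ has a closed centre. Therefore
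\begin{equation}\label{eq:trace}
\sum_y[E;y]=(\nu(E_1)\wedge\dots\wedge\nu(E_d))_\nu.
\end{equation}
The oriented $(d-1)$-cells of the dual complex of $D$ are corners. So a real $(d-1)$-chain $w$ defines an element $[w]\in\mathfrak F(Y)$. We call $w$ \emph{balanced} if it is a reduced cycle.

\begin{thm}\label{thm:symbols}
If $w$ is balanced, then $[w]$ is a real linear combination of symbols.
\end{thm}

Call a line bundle \emph{large} if its sections separate $2$-jets at any $2^{d+2}$ points. We will often use the following form of Bertini's theorem. Let $\Sigma$ be a set of fewer than $2^{d+2}$ points. Then a general section of a large bundle which vanishes on $\Sigma$ is transversal to finitely many given smooth subvarieties of positive dimension. It also misses finitely many given points outside $\Sigma$.

\subsection{An averaging argument}

Fix $I$ such that $Z=D_I$ is connected of dimension $e\ge1$, and fix large line bundles $L_1,\dots,L_e$. For $J\subset[e]=\{1,\dots,e\}$, call a tuple $s_J=(s_j)_{j\in J}$ of sections \emph{good} if the divisors $\dv s_j$ are smooth and $\sum_{i\in I}D_i+\sum_{j\in J}\dv s_j$ is snc. Its zero locus $Z(s_J)\subset Z$ is then smooth of dimension $e-|J|$, and is connected if $J\ne[e]$. We write $s=s_{[e]}$. If $s$ is good, then $Z(s)$ consists of $\delta=(L_1\cdots L_e\cdot Z)$ points. Two tuples $s^0,s^1$ give mixed tuples $s^\omega=(s_j^{\omega_j})_j$ for $\omega\in\{0,1\}^e$.

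\begin{prop}\label{prop:average}
Let $a(s;x)$ be a real function of a good tuple $s$ and a point $x\in Z(s)$. Assume that
\begin{enumerate}
\item[\rm(1)] $\sum_{x}a(s;x)=0$ for every good $s$;
\item[\rm(2)] $\sum_\omega(-1)^{|\omega|}a(s^\omega;x)=0$ whenever all the $s^\omega$ are good and vanish at $x$.
\end{enumerate}
Then $a=0$.
\end{prop}

Let $\FF\subset k$ be a finite field with $m$ elements over which $Y$, the $D_i$ and the $L_j$ are defined. For $\Sigma\subset Z(\FF)$ let $V_j(\Sigma)$ be the space of $\FF$-rational sections of $L_j$ vanishing on $\Sigma$. Set $V_J(\Sigma)=\prod_{j\in J}V_j(\Sigma)$ and $V(\Sigma)=V_{[e]}(\Sigma)$. The letter $\E$ denotes a uniform average, and all estimates are for $m\to\infty$.

The tuples and points below vary in fixed families of finite type. So the Lang--Weil estimates hold with uniform constants. In particular, a condition which holds for general sections fails with probability $o(1)$, uniformly.

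\begin{lemma}\label{lem:split}
Let $\Sigma\subset Z(\FF)$ consist of one or two points and put $c_{|\Sigma|}=1/(\delta-|\Sigma|)!$. Let $C\neq C'$ be curves through $\Sigma$, cut out on $Z$ by good $\FF$-rational tuples indexed by $[e]\setminus l$. A random $s_l\in V_l(\Sigma)$ has $\delta$ distinct rational zeros on $C$ with probability $c_{|\Sigma|}+o(1)$. It has this property on both curves with probability $c_{|\Sigma|}^2+o(1)$.
\end{lemma}

\begin{proof}
Over the open set of sections with simple zeros on $C$ and on $C'$, consider the cover which orders the zeros outside $\Sigma$ on both curves. By Lang--Weil it suffices to show that this cover is geometrically connected. That is, its geometric monodromy group should be the full product of two symmetric groups.

The group is doubly transitive on the zeros on $C$. Indeed, the variety of sections with two marked zeros is open in a vector bundle over an open subset of $C^2$.

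Now choose a section with one double zero on $C$, outside $C'$, and with all other zeros on both curves simple. The variety of sections with one marked residual zero on $C$ is a vector bundle over $C$, hence smooth. Over the strict henselisation at our section it therefore splits into trivial sheets and one irreducible double cover, which is generically \'etale. The local monodromy is thus a transposition on $C$ and is trivial on $C'$. Its conjugates generate the first symmetric group, and we conclude by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:average}]
It suffices to show that $a$ vanishes on $\FF$-rational pairs when $m$ is large. Extend $a$ by zero to tuples which are not good. For functions $f(s;x)$ of $x\in Z(\FF)$ and $s\in V(x)$, put
\[
\|f\|^2=\sum_x\E_{V(x)}f(s;x)^2,\qquad
P(f,g)=m^{-e}\sum_{x\ne y}\E_{V(x,y)}f(s;x)g(s;y).
\]
For functions $h(s;x,y)$ we use the norm $\|h\|_*^2=m^{-e}\sum_{x\ne y}\E_{V(x,y)}h^2$. Let $\chi(s)=1$ if $s$ is good and all points of $Z(s)$ are rational, and $\chi(s)=0$ otherwise. Define
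\[
Q(f,g)=\sum_x\E_{V(x)}\chi(s) f(s;x)g(s;x)+m^{-e}\sum_{x\ne y}\E_{V(x,y)}\chi(s) f(s;x)g(s;y).
\]
Then $Q(f,f)$ is $\sum_s\chi(s)\big(\sum_{x\in Z(s)}f(s;x)\big)^2$ divided by the common cardinality of the spaces $V(x)$. Hence
\begin{equation}\label{eq:Q}
0\le Q(f,f)\le\delta\|f\|^2,\qquad Q(a,a)=0.
\end{equation}

We use the Hoeffding--Efron--Stein decomposition \cite{ES}. Let $a^J(s_J;x)$ be the average of $a$ over the entries $s_j\in V_j(x)$ with $j\notin J$, and put
\[
a_J=\sum_{J'\subset J}(-1)^{|J\setminus J'|}a^{J'}.
\]
Then $a=\sum_Ja_J$ is an orthogonal decomposition, and $a_J$ has mean zero in each $s_j$ with $j\in J$. The function $a^J$ is supported on good tuples $s_J$, and these have $O(m^{e-|J|})$ rational zeros on $Z$. It follows that $\|a^J\|_*=O(\|a\|)$, and so
\begin{equation}\label{eq:star}
\|a_J\|_*=O(\|a\|).
\end{equation}
Put $b=a-a_{[e]}$. This is a signed sum of the functions $a^J$ with $J\neq[e]$.

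\smallskip
\emph{Step 1: $\|a-b\|=o(\|a\|)$.} We have
\[
a_{[e]}(s^0;x)=\E_{s^1\in V(x)}\sum_\omega(-1)^{|\omega|}a(s^\omega;x).
\]
By (2) the sum vanishes unless some mixed tuple is not good. Given a good value of any one $s^\omega$, this event has conditional probability $o(1)$ by Bertini. The claim follows from the Cauchy--Schwarz inequality.

\smallskip
\emph{Step 2: $Q(b,b)=c_1\|b\|^2+c_2P(b,b)+o(\|a\|^2)$.} Let $J,J'\ne[e]$, and let $f,g$ be functions on $V(\Sigma)$ which depend only on $s_J$ and $s_{J'}$ respectively and are supported where these tuples are good. By Cauchy--Schwarz and the bound on $\|a^J\|_*$, it suffices to prove
\begin{equation}\label{eq:mixing}
\E_{V(\Sigma)}(\chi-c_{|\Sigma|})fg=o(1)\,(\E f^2)^{1/2}(\E g^2)^{1/2}.
\end{equation}
We may fix a good value of $s_{J\cap J'}$. If only one index remains, then \eqref{eq:mixing} is the first part of Lemma \ref{lem:split}. Otherwise, divide the remaining indices into two non-empty sets $A\supset J\setminus J'$ and $B\supset J'\setminus J$. Regard $\chi-c_{|\Sigma|}$ as a kernel $\kappa(s_A,s_B)$. As in \cite{Tao}, we bound the fourth power of its operator norm by
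\[
\E_{s_A,s_A'}\big(\E_{s_B}\kappa(s_A,s_B)\kappa(s'_A,s_B)\big)^2.
\]
Choose $l\in B$. With probability $1-o(1)$, the entries other than $s_l$ form two good tuples with distinct zero curves. The average over $s_l$ is then $o(1)$ by Lemma \ref{lem:split}. This proves \eqref{eq:mixing}.

\smallskip
\emph{Step 3: $P(b,b)\ge-o(\|a\|^2)$.} Let $J\ne[e]$. Then
\begin{align*}
P(a_J,a_J)&=m^{2|J|-e}\,\E_{V_J(\emptyset)}\Big[\Big(\sum_{x}a_J(s_J;x)\Big)^2-\sum_xa_J(s_J;x)^2\Big]\\
&\ge-m^{|J|-e}\|a_J\|^2\ \ge\ -\|a\|^2/m,
\end{align*}
where $x$ runs over the rational points of $Z(s_J)$.

Now let $J\ne J'$ be proper subsets of $[e]$. By symmetry assume that $R=J'\setminus J$ is non-empty, and put $J_0=J\cap J'$. In $P(a_J,a_{J'})$ we may replace $a_{J'}$ by its average $h(s_{J_0};x,y)$ over $s_R\in V_R(x,y)$. Since $a_{J'}$ has mean zero in each variable,
\[
h=\E_{s_R\in V_R(y)}\,a_{J'}(s_{J_0},s_R;y)\,\Phi_x(s_R),\qquad \Phi_x=\prod_{j\in R}\big(m\mathbf 1_{s_j(x)=0}-1\big).
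\]
For fixed $y$ the functions $\Phi_x$ with $x\ne y$ are pairwise orthogonal, because each $L_j$ separates any three points. They have mean square $(m-1)^{|R|}$. Bessel's inequality gives
\[
\|h\|_*^2\le m^{-e}\,m^{|J_0|}\,m^{|R|}\,\|a_{J'}\|^2\le\|a\|^2/m.
\]
With \eqref{eq:star} this yields $P(a_J,a_{J'})=o(\|a\|^2)$, and Step 3 follows.

\smallskip
By \eqref{eq:Q} and the three steps, $0=Q(a,a)\ge(c_1-o(1))\|a\|^2$. Hence $a=0$.
\end{proof}

\subsection{Construction of the symbols}

\begin{proof}[Proof of Theorem \ref{thm:symbols}]
Blowing up the strata of $D$ replaces the dual complex by its barycentric subdivision, and subdividing $w$ does not change $[w]$. So we may assume that every $D_I$ is connected.

A \emph{vertex} is either a component $D_i$ or a smooth divisor of a large line bundle. We keep the two kinds apart, and call the second kind \emph{movable}. A tuple of vertices is \emph{admissible} if its sum is reduced and snc. An admissible $(d-1)$-tuple meets in a connected curve, or has empty intersection. Consider alternating chains of corners formed from vertices, with the boundary
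\[
\partial(E_1,\dots,E_d;y)=\sum_j(-1)^j(E_1,\dots,\widehat{E_j},\dots,E_d).
\]
Let $\lambda$ be a linear functional on $\mathfrak F(Y)$ which kills the symbols, and put $a(E;y)=\lambda[E;y]$. We will show that $a$ is a coboundary. Then $\lambda[w]=0$ for all such $\lambda$, as required.

The function $a$ vanishes on two kinds of chains.

(A) Let $E_0,\dots,E_d$ pass through $y$, and assume that any $d$ of them are admissible. Then $a$ kills $\sum_j(-1)^j(E_0,\dots,\widehat{E_j},\dots,E_d;y)$. Indeed, their local equations satisfy a linear relation with unit coefficients. So for $\nu$ centred at $y$, two of the values $\nu(E_j)$ agree, and $\bigwedge_{j\geq1}(\nu(E_j)-\nu(E_0))=0$.

(B) Let $R_1,\dots,R_d$ be principal divisors, written as combinations of vertices, such that every choice of one vertex from each $R_j$ is admissible. Expand $(R_1,\dots,R_d)$ multilinearly and sum over all intersection points. Then $a$ kills this chain by \eqref{eq:trace}.

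Both kinds of chains are cycles; for (B) this holds because a principal divisor has degree zero on every curve. So (A) and (B) persist when we change $a$ by a coboundary.

Assume by induction that $a$ vanishes on all corners involving fewer than $r$ of the $D_i$. Fix $I$ with $|I|=r$ and $D_I\neq\emptyset$, and put $e=d-r$. We also write $D_I$ for the tuple $(D_i)_{i\in I}$. For $i\in I$ there are principal divisors $R_i=D_i+A_i-B_i$, where $A_i$ and $B_i$ are general movable vertices.

If $e=0$, then $D_I$ is a point, and (B) applied to the $R_i$ shows that $a$ vanishes on this corner. Assume $e\ge1$.

\smallskip
\emph{Independence of the point.} Fix large bundles $L_1,\dots,L_e$. For good $s$ write $a(s;y)=a(D_I,\dv s;y)$ and $T(s)=\sum_ya(s;y)$. Suppose that all the $s^\omega$ are good. Apply (B) to the $R_i$ and to the divisors of $s_j^0/s_j^1$. By the induction hypothesis we obtain
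\[
\sum_\omega(-1)^{|\omega|}T(s^\omega)=0.
\]
Suppose in addition that all the $s^\omega$ vanish at $y$. Choose a general movable vertex through $y$ and apply (A). This writes each $a(s^\omega;y)$ as a sum of $e$ terms, of which the $j$-th is independent of $\omega_j$. Hence $a(s;y)$ satisfies condition (2) of Proposition \ref{prop:average}. That proposition, applied to $a-T/\delta$, shows that
\[
a(D_I,G_1,\dots,G_e;y)=a_I(G_1,\dots,G_e)
\]
is independent of $y$, for all movable $G_j$.

\smallskip
\emph{The cocycle condition.} Put
\[
c(G_0,\dots,G_e)=\sum_j(-1)^ja_I(G_0,\dots,\widehat{G_j},\dots,G_e).
\]
We claim that $c(G_0,\dots,G_e)=0$ if $(D_I,G_0,\dots,G_e)$ is admissible. For each non-empty $J\subset\{0,\dots,e\}$ choose a point $y_J\in D_I\cap\bigcap_{j\notin J}G_j$. Let $G'_j$ be a general movable vertex through all the $y_J$ with $j\in J$. Let $G^J$ be the tuple with entries $G'_j$ for $j\in J$ and $G_j$ for $j\notin J$.

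For $J\neq\emptyset$, the $d+1$ divisors $(D_I,G^J)$ pass through $y_J$, and any $d$ of them are admissible by Bertini. So $c(G^J)=0$ by (A) and the induction hypothesis. On the other hand $\sum_J(-1)^{|J|}c(G^J)=0$, because each term of $c$ omits one entry. This proves the claim.

\smallskip
Any cycle of movable $e$-tuples which are admissible together with $D_I$ is the boundary of its cone over a general movable vertex. By the claim, $a_I$ vanishes on all such cycles, so it is a coboundary. We can therefore subtract from $a$ the coboundary of a function supported on the tuples $(D_I,G_1,\dots,G_{e-1})$, so that $a_I$ becomes zero. This only affects corners which involve all $D_i$ with $i\in I$. Doing so for each $I$ with $|I|=r$ completes the induction step, and after the step $r=d$ we have $a=0$.
\end{proof}

\section{Forms on skeleta}\label{sec:skeleta}

Let $\X$ be a model with skeleton $\Delta$. A sheaf on $\Delta$ which is constant on open cells is determined by its sections on open stars. We write $\F(\sigma)$ for $\F(\St\sigma)$.

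\subsection{Affine functions}

Let $\varphi$ be a cellwise affine function on $\St\sigma$ with integral slopes. The corresponding monomials are the local equations of a Cartier divisor near $Y_\sigma$, and so they define a line bundle on $Y_\sigma$. By linearity, every cellwise affine function $\varphi$ on $\St\sigma$ has a real numerical class $c(\varphi)$ on $Y_\sigma$. If $\varphi$ is constant on $\sigma$, then $c(\varphi)$ is the sum of the boundary divisors of $Y_\sigma$, weighted by the outgoing slopes of $\varphi$.

\begin{defn}
Let $\Aff_\Delta(\sigma)$ be the space of cellwise affine functions $\varphi$ on $\St\sigma$ with $c(\varphi)=0$, and put $\F^1_\Delta=\Aff_\Delta/\R$.
\end{defn}

These sheaves are compatible with pull-back to finer models. They are a version on the skeleton of the harmonic functions of Gubler, Jell and Rabinoff \cite{GJR}, and the next proposition is a variant of their comparison between harmonic and smooth functions.

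\begin{prop}\label{prop:one}
On $\Xinf$ we have $\varinjlim\rho^{-1}\Aff_\Delta=\Aff$ and $\varinjlim\rho^{-1}\F^1_\Delta=\T^1$.
\end{prop}

\begin{proof}
Let $f$ be a rational function on an alteration which is invertible at $x\in\Xinf$. By Lemma \ref{lem:limit} it is invertible on some $U_\sigma$ containing $x$. Then $v(f)$ is cellwise affine on $\St\sigma$, and $f$ trivialises its line bundle. So $v(f)\in\Aff_\Delta(\sigma)$.

Conversely, $\Aff_\Delta(\sigma)$ is spanned by functions $\varphi$ with integral slopes. Numerically trivial line bundles over $k$ are torsion, so we may assume that the line bundle of $\varphi$ is trivial. Lift a trivialisation on finitely many charts $\mathcal U_\alpha$ covering $Y_\sigma$. After adding a constant to $\varphi$, we obtain rational functions $f_\alpha$ such that $v(f_\alpha)=\varphi$ on $\spe^{-1}(\mathcal U_\alpha\cap Y_\sigma)$, and $f_\alpha/f_\beta$ reduces to $1$ on $\mathcal U_\alpha\cap\mathcal U_\beta\cap Y_\sigma$.

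Let $x\in U_\sigma$. The sets $\spe^{-1}(\mathcal U_\alpha)$ are closed, so those which contain $x$ cover a neighbourhood of $x$. For any two of them $|f_\alpha/f_\beta-1|<1$ near $x$. Hence $\varphi=v(f_\alpha)$ near $x$.
\end{proof}

\subsection{Forms of top degree}

Consider a family $w=(w_t)$ of constant forms $w_t\in\bigwedge^nM_t\otimes\R$ on the $n$-cells $t\supset\sigma$. If $\tau\supset\sigma$ is a facet of $t$, write $w_t=w_{t,\tau}\wedge u_t$. Here $u_t$ is the generator of $M_t^\tau$ which is positive on $t$, and $w_{t,\tau}\in\bigwedge^{n-1}M_\tau\otimes\R$.

\begin{defn}
The family $w$ is \emph{balanced} if $\sum_{t\supset\tau}w_{t,\tau}=0$ for every $(n-1)$-cell $\tau\supset\sigma$. Let $\Omega_\Delta(\sigma)$ be the space of balanced families.
\end{defn}

Generators of $\bigwedge^nM_t$ correspond to orientations of $t$. So $\Omega_\Delta$ is the sheaf of real Borel--Moore $n$-cycles on $\Delta$.

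The wedge product maps $\bigwedge^n\F^1_\Delta$ to $\Omega_\Delta$. Indeed, given $n$ elements of $\F^1_\Delta(\tau)$, we may assume after a linear change that the last one vanishes on $\tau$. Its outgoing slopes add up to its degree on the curve $Y_\tau$, which is zero.

\begin{prop}\label{prop:top}
Pull-back to a finer model preserves balanced families, and $\varinjlim\rho^{-1}\Omega_\Delta=\T^n$ on $\Xinf$, compatibly with wedge products.
\end{prop}

\begin{proof}
Let $w\in\Omega_\Delta(\sigma)$ and put $Y=Y_\sigma$ and $e=\dim Y$. If $e=0$, then $w$ lies in $\bigwedge^n\F^1_\Delta(\sigma)$, and all claims made about $w$ below are clear. Assume $e\ge1$. Choose a generator $\mu$ of $\bigwedge^{n-e}M_\sigma$ and write $w_t=\mu\wedge w'_t$ with $w'_t\in\bigwedge^eM_t^\sigma\otimes\R$. The $w'_t$ form a balanced chain $w'$ on the dual complex of the boundary of $Y$. By Theorem \ref{thm:symbols},
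\begin{equation}\label{eq:symbol}
[w']=\sum_ir_i\{g_{i1},\dots,g_{ie}\},\qquad r_i\in\R,\quad g_{ij}\in k(Y)^*.
\end{equation}

Let $\sigma'$ be a cell of a finer model whose interior maps to the interior of $\sigma$. We have a morphism $Y'=Y_{\sigma'}\to Y$. Let $t'\supset\sigma'$ be an $n$-cell. If $t'$ maps to a cell of dimension less than $n$, the pull-back of $w$ to $t'$ is zero. Otherwise its interior maps to an $n$-cell $t$, and by \eqref{eq:slope} the basis of $M_t^\sigma$ pulls back to the values of $\nu_{t'}$ on the boundary equations of $Y$ at $Y_t$.

If $Y'\to Y$ is not dominant, these values have rank less than $e$. So the pull-back of $w$ to $\St\sigma'$ is zero. If $Y'\to Y$ is dominant, let $\nu$ be the restriction of $\nu_{t'}$ to $k(Y)$. Then in both cases for $t'$ we get
\begin{equation}\label{eq:pullback}
w|_{t'}=\mu\wedge[w']_\nu=\mu\wedge\sum_ir_i\,\nu(g_{i1})\wedge\dots\wedge\nu(g_{ie}).
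\end{equation}
Here $\mu$ may be represented by $dv(z_1)\wedge\dots\wedge dv(z_{n-e})$, for any monomials $z_j$ at the generic point of $Y$ which lift a basis of $M_\sigma$ and are invertible over $t'$. Indeed, another choice changes the factors by elements of $\nu(k(Y)^*)$, and this group has rank at most $e$.

Take $\dim\sigma'=n-1$, so that $Y'$ is a curve. The pull-back is zero unless $e=1$ and $Y'\to Y$ is dominant. In that case \eqref{eq:pullback} is balanced along $\sigma'$, because principal divisors on $Y'$ have degree zero. This proves the first claim.

Now fix $x\in\Xinf$. By Proposition \ref{prop:one}, the space $\bigwedge^n\T^1_x$ maps both onto $\T^n_x$ and to the stalk of $\varinjlim\rho^{-1}\Omega_\Delta$. The two maps have the same kernel. Indeed, the tropicalisation of $U_\sigma$ by invertible rational functions is the image of $\St\sigma$ under a cellwise affine map. A constant $n$-form vanishes on this image exactly when its pull-back to each $n$-cell vanishes.

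It remains to show that the second map is surjective. Represent a germ by $w\in\Omega_\Delta(\sigma)$, where $\rho(x)$ lies in the interior of $\sigma$. Suppose first that the closure $W$ of $\spe(x)$ is a proper subset of $Y$. The set $\spe^{-1}(W)$ is open, so on a finer model it contains the neighbourhood $U_{\sigma'}$ of $x$. Then $Y'\to Y$ is not dominant, and the germ is zero.

Suppose that $\spe(x)$ is the generic point of $Y$. Lift the $g_{ij}$ in \eqref{eq:symbol} to units $\tilde g_{ij}$ in the local ring of $\X$ at that point. On a finer model, the $\tilde g_{ij}$ and the $z_j$ are invertible on the neighbourhood $U_{\sigma'}$ of $x$, and $Y'\to Y$ is dominant. By \eqref{eq:slope} and \eqref{eq:pullback}, on $\St\sigma'$ we have
\[
w=\sum_ir_i\,dv(z_1)\wedge\dots\wedge dv(z_{n-e})\wedge dv(\tilde g_{i1})\wedge\dots\wedge dv(\tilde g_{ie}).\qedhere
\]
\end{proof}

Lemma \ref{lem:limit}, the two propositions and the continuity of sheaf cohomology give
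\begin{equation}\label{eq:colim}
\HH^q(\Xinf,\T^p)=\varinjlim_\X\HH^q(\Delta,\F),\qquad (p,\F)=(0,\R),\ (1,\F^1_\Delta),\ (n,\Omega_\Delta).
\end{equation}

\section{Poincar\'e duality}\label{sec:PD}

\subsection{Collared models}

Let $\X$ be a model. Choose relatively ample hypersurfaces $H_1,\dots,H_n$ whose reductions are transversal to each other on every stratum. Their local equations $h_j$ can be taken among the smooth coordinates of the charts. Choose $\varpi$ with $0<|\varpi|<1$ and blow up the ideals $(h_j,\varpi)$. In a chart this replaces the affine line with coordinate $h_j$ by a semistable curve with skeleton $[0,v(\varpi)]$. So the result is again a model. We call it \emph{collared}. Collared models are cofinal.

\begin{lemma}\label{lem:collar}
Let $\Delta$ be the skeleton of a collared model. Its dualising complex with real coefficients is $\Omega_\Delta[n]$. If $n=2$, then every edge lies in a $2$-cell, and the boundary of every component of the special fibre supports a divisor of positive square.
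\end{lemma}

\begin{proof}
The complex $\Delta$ has one cell $\sigma\times[0,v(\varpi)]^J$ for each old cell $\sigma$, each $J\subset[n]$, and each component of $Y_\sigma\cap\bigcap_{j\in J}H_j$. We must show that local homology vanishes in degrees less than $n$.

Near a point where a collar coordinate equals $v(\varpi)$, the complex is a product with a half-open interval. All local homology vanishes there.

Any other point lies in a cell whose open stratum $Z$ is obtained from an old open stratum by intersecting with the $H_j$ for $j\in J$ and removing the $H_j$ for $j\notin J$. So $Z$ is affine; if $J=[n]$ it is a point. Put $e=\dim Z$. Near our point, $\Delta$ is the product of $\R^{n-e}$ and the cone over the dual complex of the boundary of $Z$. The reduced cohomology of this dual complex in degree $i-1$, with $\ell$-adic coefficients, is the weight zero part of $\HH^i_c(Z,\mathbb Q_\ell)$. By Artin vanishing it is zero for $i<e$. This proves the first claim.

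Let $n=2$. An old component has an ample curve in its boundary. A new component is either a $\mathbb P^1$-bundle over a curve, whose boundary contains a section and a fibre, or $\mathbb P^1\times\mathbb P^1$, whose boundary contains both rulings. In each case the boundary supports a divisor of positive square, and every boundary curve meets another one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
For a collared model, Verdier duality and Lemma \ref{lem:collar} give perfect pairings
\[
\HH^q(\Delta,\Omega_\Delta)\times\HH^{n-q}(\Delta,\R)\to\HH^n(\Delta,\Omega_\Delta)\cong\R.
\]
By \eqref{eq:colim}, the integral is non-zero on $\HH^n(\Delta,\Omega_\Delta)$ once the model is fine enough. Hence the integration pairing between $\HH^q(\Xinf,\T^n)$ and $\HH^{n-q}(\Xinf,\R)$ has zero kernel on both sides. Averaging over finite $G$-orbits shows that the same holds on the invariants. By Lemma \ref{lem:descent} these are $\HH^{n,q}(X)$ and the finite dimensional space $\HH^{0,n-q}(X)$. So the pairing is perfect.

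If $0\neq\alpha\in\HH^{n,0}(X)$, then $\alpha\wedge J\alpha$ is a non-zero form of constant sign. Thus $\int\alpha\wedge N^n\alpha\ne0$ and $N^n$ is injective, as Jell observed (see \cite[Remark 1.2]{Liu}). By duality its source and target have the same finite dimension.
\end{proof}

\subsection{Surfaces}

Let $n=2$, and let $\Delta$ be the skeleton of a collared model. We write $\F^1=\F^1_\Delta$, and denote vertices by $o$, edges by $\epsilon$ and $2$-cells by $t$. Each $2$-cell is a triangle or a rectangle. So any choice of slopes $m_\epsilon$ along the edges at $o$ extends to a cellwise affine function $\varphi$ on $\St o$, unique up to a constant, and $c(\varphi)=\sum m_\epsilon Y_\epsilon$.

\begin{lemma}\label{lem:selfdual}
The wedge product $\F^1\otimes\F^1\to\Omega_\Delta$ identifies $\F^1[2]$ with the Verdier dual of $\F^1$.
\end{lemma}

\begin{proof}
For each cell $\sigma$ we must show that $\HH_c^*(\St\sigma,\F^1)$ is concentrated in degree $2$ and is dual to $\F^1(\sigma)$. This cohomology is computed by the cellular complex with terms $\F^1(\tau)$ in degree $\dim\tau$, for $\tau\supset\sigma$.

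For a $2$-cell $t$, the space $\F^1(t)=M_t\otimes\R$ is a symplectic plane, so the claim holds.

Let $\epsilon$ be an edge lying in $r\geq1$ two-dimensional cells. A cellwise affine function on $\St\epsilon$ has $r+1$ slopes, and $c(\varphi)=0$ is one linear condition. So $\F^1(\epsilon)$ is an $r$-dimensional subspace of the symplectic space $\bigoplus_{t\supset\epsilon}\F^1(t)$. It is isotropic because wedge products are balanced. Hence it is Lagrangian, which proves the claim for $\epsilon$.

For a vertex $o$ the complex is
\[
\F^1(o)\to\bigoplus_{\epsilon\ni o}\F^1(\epsilon)\to\bigoplus_{t\ni o}\F^1(t).
\]
The first map is injective. The kernel of the second is the space $S$ of families $(\beta_t)$ which lie in $\F^1(\epsilon)$ along each edge at $o$. Since the $\F^1(\epsilon)$ are Lagrangian, the annihilator of its image is also $S$. It remains to show that $S=\F^1(o)$. An element of $S$ is the differential of a function $\varphi$ with $c(\varphi)\cdot Y_\epsilon=0$ for all $\epsilon\ni o$. Then $c(\varphi)^2=0$, and by Lemma \ref{lem:collar} the class $c(\varphi)$ is orthogonal to a divisor of positive square. The Hodge index theorem gives $c(\varphi)=0$.
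\end{proof}

The next lemma extends to polystable models the case of Liu's conjecture proved in \cite[Theorem 1.1(2)]{Liu}, for surfaces.

\begin{lemma}\label{lem:boundary}
The boundary map $\HH^0(\Delta,\F^1)\to\HH^1(\Delta,\R)$ is an isomorphism.
\end{lemma}

\begin{proof}
Fix a relatively ample line bundle $L$. Weight each edge by $L\cdot Y_\epsilon$ divided by its lattice length. A global section of $\Aff_\Delta$ is harmonic on this weighted graph, hence constant. So the boundary map is injective.

Represent a class in $\HH^1(\Delta,\R)$ by a cellular cocycle which is coclosed on the weighted graph. Dividing by lengths gives slopes $m_\epsilon$ on the oriented edges. They define a function $\varphi_o$ on each $\St o$. The class $E_o=c(\varphi_o)$ satisfies $E_o\cdot L=0$, so $E_o^2\le0$ by the Hodge index theorem. We have
\[
\sum_oE_o^2=\sum_{\epsilon=[o,o']}m_\epsilon\,(E_o\cdot Y_\epsilon-E_{o'}\cdot Y_\epsilon).
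\]
The function $\varphi_o-\varphi_{o'}$ is constant on $\epsilon$, and the bracket is the sum of its outgoing slopes. On a triangle this slope is zero by the cocycle condition. On a rectangle $t=[0,a_t]\times[0,b_t]$, the cocycle is the coboundary of $\mu_txy$ plus an affine function, for some $\mu_t\in\R$. The bottom and top edges contribute
\[
-m_{\rm bottom}\,\mu_ta_t+m_{\rm top}\,\mu_ta_t=\mu_t^2a_tb_t,
\]
and so do the other two edges. Therefore $\sum_oE_o^2=2\sum_t\mu_t^2a_tb_t\ge0$.

It follows that all $\mu_t$ and all $E_o^2$ vanish. By the Hodge index theorem, all $E_o$ vanish. So the differentials of the $\varphi_o$ glue to a section of $\F^1$, which maps to the given class up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Theorem \ref{thm:top} gives (1) and (2) for $p=0,2$, and (3) in bidegree $(2,0)$.

By Lemma \ref{lem:selfdual}, the groups $\HH^q(\Delta,\F^1)$ and $\HH^{2-q}(\Delta,\F^1)$ are dual for every collared model. Pass to the limit and to $G$-invariants as before, and apply Lemma \ref{lem:descent}. We find that the pairing
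\begin{equation}\label{eq:pairing}
\HH^{1,q}(X)\times\HH^{1,2-q}(X)\to\R
\end{equation}
has zero kernel on both sides. In the same way, Lemma \ref{lem:boundary} and \eqref{eq:exp} show that $N\colon\HH^{1,0}(X)\to\HH^{0,1}(X)$ is an isomorphism. So $\HH^{1,0}(X)$ and $\HH^{1,2}(X)$ are finite dimensional and dual to each other. By \eqref{eq:adjoint}, the map $N\colon\HH^{2,1}(X)\to\HH^{1,2}(X)$ is, up to sign, the transpose of this isomorphism. This proves (3).

It remains to show that $\HH^{1,1}(X)=\Lambda\otimes\R$ is finite dimensional, where $\Lambda=\HH^1(X^{\an},\T^1_\Z)$. Fix a prime $\ell$ which is invertible in $k$.

First, $\Lambda/\ell$ is finite. To see this, let $f$ be an invertible function with $|f|=1$ near $x$. The reduction of $f(x)$ lies in $k$: otherwise $f$ would be an open map taking $x$ to the Gauss point, and $|f|$ would not be constant near $x$. So $f$ is locally an $\ell$-th power. It follows that
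\[
\T^1_\Z/\ell=\OO^*/\ell=R^1\varepsilon_*\mu_\ell,
\]
where $\varepsilon$ is the map from the \'etale site to the topological space $X^{\an}$. This space has cohomological dimension at most $2$. By the Leray spectral sequence, $\HH^1(X^{\an},\T^1_\Z/\ell)$ is therefore a subquotient of the finite group $\HH^2_{\text{\'et}}(X,\mu_\ell)$, see \cite{Ber93}. It contains $\Lambda/\ell$, because $\T^1_\Z$ is torsion free.

Second, the pairing \eqref{eq:pairing} takes integer values on $\Lambda$. Since $\HH^2$ is right exact, $\HH^2(X^{\an},\T^2_\Z)$ is generated by classes $\eta\wedge d'v(f_1)\wedge d'v(f_2)$, where $f_1,f_2$ are invertible on an open set $W$ and $\eta\in\HH^2_c(W,\Z)$. By the construction of the integral in \cite{CLD}, such a class integrates, up to sign, to the value of $\eta$ on an integral Borel--Moore cycle. This cycle is the preimage under $(f_1,f_2)$ of the skeleton of $\mathbb G_m^2$, weighted by local degrees.

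Now let $\Lambda'$ be a saturated subgroup of finite rank $r$ in $\Lambda/\mathrm{torsion}$. The pairing is integral and non-degenerate, so it embeds $\Lambda'$ in a finitely generated free group. Hence $\Lambda'\cong\Z^r$. Saturation gives $r\le\dim_{\FF_\ell}\Lambda/\ell$. So $\Lambda$ has finite rank, which completes the proofs of (1) and (2).
\end{proof}

\section{Corollaries and examples}

Write $b_i=\dim\HH^i(X^{\an},\R)$ and $h^{p,q}=\dim\HH^{p,q}(X)$.

\begin{cor}
The tropical Hodge diamond of a smooth proper connected surface over $K$ is
\[
\begin{array}{ccccc}&&1&&\\&b_1&&b_1&\\b_2&&h^{1,1}&&b_2\\&b_1&&b_1&\\&&1&&\end{array}
\]
with $b_2\le h^{1,1}<\infty$.
\end{cor}

\begin{proof}
This follows from Theorem \ref{thm:surface}, since the isomorphism $N^2$ factors through $\HH^{1,1}(X)$.
\end{proof}

Jell, Rau and Shaw observed that the symmetry conjecture would split the long exact sequence of the tropical exponential sequence into short ones \cite[Section 3]{JRS}. For Berkovich surfaces this now holds.

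\begin{cor}
For a smooth proper connected surface $X$ over $K$ and $q\ge1$, the sequence
\[
0\to\HH^q(X^{\an},\Aff)\to\HH^{1,q}(X)\xrightarrow{N}\HH^{0,q+1}(X)\to0
\]
is exact.
\end{cor}

\begin{proof}
On $(0,q)$-forms we have $Nd'=d''$, so $N$ is the boundary map of \eqref{eq:exp} up to sign in every degree. By Theorem \ref{thm:surface}(3), the map $N\colon\HH^{1,q}(X)\to\HH^{0,q+1}(X)$ is surjective for all $q\geq0$.
\end{proof}

\begin{example}
If $X$ has good reduction, then $X^{\an}$ is contractible \cite{Ber99}. So $\HH^{n,q}(X)=0$ for $q<n$ and $\HH^{n,n}(X)=\R$. For a surface with good reduction, $\HH^{p,q}(X)=0$ whenever $p\ne q$. Over a field with residue field $\mathbb C$, the top group $\HH^{1,1}$ of a curve can instead be infinite dimensional \cite{Jell}.
\end{example}

\begin{example}
Let $A$ be an abelian variety of dimension $n$ over $K$ whose reduction has toric rank $r$. Then $A^{\an}$ retracts onto a real torus of dimension $r$. Theorem \ref{thm:top} gives $h^{n,q}(A)=\binom{r}{n-q}$.
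\end{example}

\begin{thebibliography}{ALPT}
\bibitem[ALPT]{ALPT} K.~Adiprasito, G.~Liu, I.~Pak, M.~Temkin, \emph{Log smoothness and polystability over valuation rings}, arXiv:1806.09168.
\bibitem[AP]{AP} O.~Amini, M.~Piquerez, \emph{Hodge theory for tropical varieties}, arXiv:2007.07826.
\bibitem[BS]{BS} S.~Balkan, S.~Schreieder, \emph{Cycle conjectures and birational invariants over finite fields}, arXiv:2406.14438.
\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[Ber99]{Ber99} V.~Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).
\bibitem[CLD]{CLD} A.~Chambert-Loir, A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.
\bibitem[ES]{ES} B.~Efron, C.~Stein, \emph{The jackknife estimate of variance}, Ann. Statist. 9 (1981).
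\bibitem[Gar]{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[Gub]{Gub} W.~Gubler, \emph{Local heights of subvarieties over non-archimedean fields}, J. Reine Angew. Math. 498 (1998).
\bibitem[GJR]{GJR} W.~Gubler, P.~Jell, J.~Rabinoff, \emph{Forms on Berkovich spaces based on harmonic tropicalizations}, arXiv:2111.05741.
\bibitem[HL]{HL} E.~Hrushovski, F.~Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Studies 192, 2016.
\bibitem[Jel]{Jell} P.~Jell, \emph{Tropical Hodge numbers of non-archimedean curves}, arXiv:1706.05895.
\bibitem[JRS]{JRS} P.~Jell, J.~Rau, K.~Shaw, \emph{Lefschetz $(1,1)$-theorem in tropical geometry}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018), Article 11.
\bibitem[JW]{JW} P.~Jell, V.~Wanner, \emph{Poincar\'e duality for the tropical Dolbeault cohomology of non-archimedean Mumford curves}, arXiv:1612.01889.
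\bibitem[Liu]{Liu} Y.~Liu, \emph{Monodromy map for tropical Dolbeault cohomology}, arXiv:1704.06949.
\bibitem[MZ]{MZ} G.~Mikhalkin, I.~Zharkov, \emph{Tropical eigenwave and intermediate Jacobians}, in: Homological mirror symmetry and tropical geometry, Springer, 2014, 309--349.
\bibitem[Tao]{Tao} T.~Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. 10 (2015).
\end{thebibliography}

\end{document}
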